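\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\title[The formal principle for flat normal bundles]{On the formal principle for neighborhoods with flat normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

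\begin{document}

\begin{abstract}
We prove that a non-uniruled compact K\"ahler manifold satisfies Grauert's formal principle in all embeddings with Brjuno flat normal bundle if and only if its Green--Lazarsfeld set is finite. We also prove that, for any compact complex manifold and almost every sum of unitary flat line bundles as normal bundle, formally linearizable neighborhoods are linearizable.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a compact submanifold of a complex manifold $X$. Grauert's formal principle asks whether the germ of $X$ along $Y$ is determined by its formal completion. The answer is yes if the normal bundle is negative or sufficiently positive \cite{Gr,HR,G,Hi}. When the normal bundle is flat, small divisors appear. Arnol'd \cite{A} showed that the principle can fail for an elliptic curve in a surface, and that it holds under a Diophantine condition. His theorem has been extended to complex tori \cite{IP,GS}, to the product of an elliptic curve and a projective space by Koike and Stolovitch \cite{KS}, and to hyperelliptic manifolds \cite{Wu}; see also \cite{SW}. For arbitrary $Y$, Gong and Stolovitch \cite{GS21} gave a criterion in terms of the norms of solution operators of \v Cech equations, and Ogawa \cite{O} obtained a Brjuno-type condition for curves in surfaces. In all these results on the flat case, one of the two neighborhoods is the linear one.

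The purpose of this article is to decide for which manifolds an arithmetic condition on the normal bundle implies the formal principle itself, for neighborhoods which need not be linearizable. We work in the following setting.

\begin{itemize}
\item $Y$ is a compact connected complex manifold of dimension $n$, with universal covering $\widetilde Y$ and fundamental group $\Gamma$.
\item $\T=\Hom(\Gamma,{\rm U}(1))$, and $\T^0$ is its identity component. We use the Haar measure and the distance $\dist(\chi,\chi')=\frac12\max_i|\chi(\gamma_i)-\chi'(\gamma_i)|$, where the $\gamma_i$ form a finite generating set of $\Gamma$.
\item For $\chi\in\T$, $L_\chi$ is the unitary flat line bundle whose sections are the functions $u$ on $\widetilde Y$ with $u\circ\gamma=\chi(\gamma)u$.
\item A \emph{neighborhood} of $Y$ is a germ along $Y$ of a complex manifold $X\supset Y$ of dimension $n+d$. Its formal completion is $\widehat X$ and its normal bundle is $N$.
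\end{itemize}

\begin{definition}
A neighborhood $X$ \emph{satisfies the formal principle} if every neighborhood $X'$ with $\widehat X'\cong\widehat X$ is biholomorphic to $X$. It is \emph{(formally) full-linearizable} if it is (formally) isomorphic to the germ of $N$ along the zero section.
\end{definition}

\begin{definition}\label{def:brjuno}
Let $N=L_{\chi_1}\oplus\dots\oplus L_{\chi_d}$. For $P\in\Z^d$ put $\chi^P=\prod\chi_i^{P_i}$ and $|P|=\sum|P_i|$. We say that $N$ is \emph{Brjuno} if
\begin{equation}\label{brjuno}
\sum_{j\ge0}2^{-j}\log\frac1{\Omega(2^j)}<\infty,\qquad\text{where}\quad\Omega(m)=\min_{0<|P|\le m}\dist(\chi^P,1).
\end{equation}
\end{definition}

The $\chi_i$ are then multiplicatively independent. By the Borel--Cantelli lemma, almost every $d$-tuple in a closed subgroup of $\T$ of positive dimension is Brjuno.

The (unitary) \emph{Green--Lazarsfeld set} \cite{GL} is
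\[
\cG(Y)=\{\chi\in\T\mid H^1(\Gamma,\C_\chi)\neq0\}.
\]
Recall that, for $Y$ K\"ahler, $K_Y$ is pseudo-effective if and only if $Y$ is not uniruled \cite{BDPP,Ou}. Here is our main theorem.

\begin{theorem}\label{thm:main}
Let $Y$ be a compact K\"ahler manifold with $K_Y$ pseudo-effective. The following are equivalent.
\begin{enumerate}
\item[(a)] Every neighborhood of $Y$ with Brjuno normal bundle, of any codimension, satisfies the formal principle.
\item[(b)] Every formal isomorphism between such neighborhoods converges.
\item[(c)] $\cG(Y)$ is finite.
\end{enumerate}
\end{theorem}

Thus the validity of Arnol'd's theorem depends only on the fundamental group. Condition (c) holds if $\Gamma$ is abelian, and more generally if $Y$ does not fiber over a hyperbolic orbifold curve. For generic normal bundles we get the following alternative.

\begin{theorem}\label{thm:generic}
Let $Y$ be as in Theorem \ref{thm:main}, with $b_1(Y)>0$. For almost every $(L_1,\dots,L_d)\in{\rm Pic}^0(Y)^d$, the following holds with $N=\bigoplus L_i$.
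\begin{enumerate}
\item[(i)] If the Albanese image of $Y$ is not a curve of genus $\ge2$, every neighborhood with normal bundle $N$ satisfies the formal principle.
\item[(ii)] If it is such a curve and $d\ge2$, some neighborhood with normal bundle $N$ does not satisfy it.
\end{enumerate}
\end{theorem}

\begin{remark}
The neighborhoods concerned are in general not linearizable. Let $Y=\{f=0\}$ be a smooth ample hypersurface of an abelian variety of dimension $\ge3$, let $L$ be a Brjuno line bundle on this variety with fiber coordinate $v$, and let $f_1\ne0$ be a section of $\cO(Y)\otimes L^{-1}$. Then $X=\{f+vf_1=0\}\subset L$ satisfies the formal principle by Theorem \ref{thm:main}, although $T_X|_Y\to N$ does not split.
\end{remark}

Both theorems are deduced from two results which need no K\"ahler assumption. For a holomorphic vector bundle $E$ on $Y$, put
\[
Z(E)=\{\chi\in\T\mid H^0(Y,E\otimes L_\chi)\ne0\}.
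\]
Following \cite{U,K,GS21}, we call $X$ \emph{formally vertically linearizable} if $Y$ has local systems of formal defining functions $\hat u_j=(\hat u_j^1,\dots,\hat u_j^d)$ which induce the flat coordinates of $N$ and satisfy $\hat u_j=T_{jk}\hat u_k$, where the $T_{jk}$ are the constant transition matrices of $N$.

\begin{theorem}\label{thm:conv}
Assume that $Z(T_Y)$ is a finite set of torsion characters. Let $X$ be a formally vertically linearizable neighborhood of $Y$ with Brjuno normal bundle. Then every formal isomorphism from $\widehat X$ to the completion of another neighborhood converges.
\end{theorem}

\begin{theorem}\label{thm:div}
Let $\Lambda$ be a cocompact Fuchsian group acting on the disc $\D$, let $\Gamma\to\Lambda$ be a homomorphism, and let $\pi\colon\widetilde Y\to\D$ be a non-constant equivariant holomorphic map. Let $d\geq 2$, and let $\chi_1,\dots,\chi_d\in\T$ be multiplicatively independent, with $\chi_1,\chi_2$ pulled back from unitary characters of $\Lambda$. Put $\kappa=\chi_2\chi_1^{-2}$, and assume that $\D$ carries a holomorphic $1$-form $\alpha\ne0$ with $\gamma^*\alpha=\overline{\kappa(\gamma)}\,\alpha$ for $\gamma\in\Lambda$. Then some neighborhood of $Y$ with normal bundle $\bigoplus L_{\chi_i}$ does not satisfy the formal principle.
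\end{theorem}

If $\Lambda$ is torsion free, $\alpha$ exists by the Riemann--Roch theorem. So for a curve of genus $\ge2$ in a threefold, no Diophantine condition on $\chi_1,\chi_2$ implies the formal principle. In contrast, the counterexamples of \cite{A,U,LTV,FT} have Liouville or torsion normal bundles.

This failure does not affect the linear neighborhood. For a Hermitian holomorphic bundle $E$, let $\varepsilon(E)>0$ be the best constant in $\|\db u\|_{L^2}\ge\varepsilon(E)\|u\|_{L^2}$, for smooth sections $u$ orthogonal to $H^0(Y,E)$.

\begin{theorem}\label{thm:lin}
Let $N$ be a unitary flat vector bundle on a compact complex manifold $Y$. Put $\varepsilon_k=\varepsilon((T_Y\oplus N)\otimes S^kN^*)$ and $\omega(m)=\min(1,\varepsilon_2,\dots,\varepsilon_m)$. If
\begin{equation}\label{spectral}
\sum_{j\ge1}2^{-j}\log\frac1{\omega(2^j)}<\infty,
\end{equation}
then every formally full-linearizable neighborhood with normal bundle $N$ is full-linearizable. Condition \eqref{spectral} holds in each of the following cases.
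\begin{enumerate}
\item[(i)] $Y$ is arbitrary and $N=\bigoplus L_{\chi_i}$, for almost every $(\chi_i)\in\T^d$.
\item[(ii)] $Z(T_Y)$ is a finite set of torsion characters, $N=\bigoplus L_{\chi_i}$, and \eqref{brjuno} holds when the $P$ with $\chi^P=1$ are omitted.
\item[(iii)] $K_Y$ is ample, $d\ge2$, and the closure of the monodromy group of $N$ contains ${\rm SU}(d)$.
\end{enumerate}
\end{theorem}

The first assertion is a variant of the criterion of \cite{GS21}; its advantage is that the hypothesis can be checked. Case (iii) involves no arithmetic condition.

\begin{corollary}\label{cor:rigid}
Assume that $H^1(Y,L_\chi)=H^1(Y,T_Y\otimes L_\chi)=0$ for one $\chi\in\T^0$. Then, for almost every $(\chi_i)\in(\T^0)^d$, every neighborhood of $Y$ with normal bundle $\bigoplus L_{\chi_i}$ is full-linearizable.
\end{corollary}

This applies to tori, and to $\mathbb P(E)$ for any semistable bundle $E$ on an elliptic curve, without the splitting hypothesis and the Condition $\ast$ of \cite{KS}. By Lemma \ref{lem:Z} and the K\"unneth formula, it also applies to any product of two non-uniruled compact K\"ahler manifolds with $b_1>0$.

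\begin{remark}
The hypothesis on $K_Y$ cannot be removed from Theorems \ref{thm:main} and \ref{thm:generic}: see Proposition \ref{prop:ruled}. We do not treat the case $d=1$ of Theorem \ref{thm:generic}(ii), except for the neighborhoods covered by Theorem \ref{thm:conv}.
\end{remark}

Let us outline the proofs. We replace transition functions by one global $\db$-equation on $Y$, whose unknown is a power series in the normal variables (\S\ref{sub:exp}). The \L ojasiewicz inequality converts its small divisors into distances in $\T$ (\S\ref{sub:sd}). For Theorem \ref{thm:conv}, we first parametrize $X$ along its formal foliation. The equation of a formal isomorphism then contains no normal derivative, and the counting argument of Siegel and Brjuno applies (\S\ref{sec:conv}). For Theorem \ref{thm:div}, we start from a neighborhood which maps meromorphically onto a Stein surface. The holomorphic functions of this surface allow us to change the complex structure without changing its jet along $Y$ (\S\ref{sec:div}). Theorem \ref{thm:lin} is proved in \S\ref{sec:lin} by a Newton scheme.

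\section{Some fundamentals}

We use two standard facts from formal obstruction theory \cite{Gr,G,K,GS21}. Let $N$ be unitary flat. If $H^1(Y,N\otimes S^kN^*)=0$ for all $k\ge2$, then $X$ is formally vertically linearizable. If moreover $H^1(Y,T_Y\otimes S^kN^*)=0$ for all $k\ge1$, then $X$ is formally full-linearizable. Note also that $Z(\cO_Y)=\{1\}$, by the maximum principle.

\subsection{Norms of formal sections}

Fix an integer $s>n$ and a finite covering of $Y$ by coordinate balls. Let $E$ be a fixed Hermitian bundle and $F$ a unitary flat bundle. For a smooth section $u$ of $E\otimes F$, let $\|u\|_s^2$ be the sum of the squared Sobolev $H^s$-norms of its components on these balls, in fixed frames of $E$ and flat unitary frames of $F$. If $E$ is holomorphic, $\partial$ denotes the $(1,0)$-part of the Chern connection. Summing the usual Sobolev and elliptic inequalities over the components, we get
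\begin{gather}
\|u\otimes u'\|_s\le C\|u\|_s\|u'\|_s,\qquad \|u\|_{C^1}+\|\partial u\|_s\le C\|u\|_{s+1},\label{sob}\\
\|u\|_{s+1}\le C\bigl(\|\db u\|_s+\|u\|_{L^2}\bigr),\label{ell}
\end{gather}
with $C$ independent of the flat bundles and of their ranks.

Let $N$ be unitary flat, with flat fiber coordinates $v$. We give $S^kN^*$ the metric induced from $(N^*)^{\otimes k}$. Multiplication of polynomials then has norm $\le1$, and the derivative $\partial_v\colon S^kN^*\to N^*\otimes S^{k-1}N^*$ has norm $k$. A \emph{formal section} of $E$ is a series $\xi(y,v)=\sum\xi_k$ with $\xi_k\in C^\infty(Y,E\otimes S^kN^*)$. The operators $\partial$ and $\db$ act on its coefficients. We put
\[
\|\xi\|_{s,r}=\sum_k\|\xi_k\|_s\,r^k,
\]
and say that $\xi$ \emph{converges} if $\|\xi\|_{s+1,r}<\infty$ for some $r>0$. In that case $\xi$ is of class $C^1$ on $\{|v|<r\}$ and holomorphic in $v$.

A power series $R=\sum R_\nu$, with $R_\nu\in C^\infty(Y,E'\otimes S^\nu E^*)$, is called \emph{analytic} if $\|R_\nu\|_s$ grows at most exponentially. By the Cauchy estimates, this is the case for the Taylor series of a smooth fiberwise holomorphic map defined near the zero section of $E$. By \eqref{sob}, there is then $M$ such that
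\begin{equation}\label{multi}
\|R_\nu(u_1,\dots,u_\nu)\|_s\le M^\nu\|u_1\|_s\cdots\|u_\nu\|_s\qquad(\nu\ge1)
\end{equation}
for sections $u_i$ of $E\otimes F_i$, with $F_i$ unitary flat. In particular $\|R(\xi)-R_0\|_{s,r}\le 2M\|\xi\|_{s,r}$ if $\xi_0=0$ and $\|\xi\|_{s,r}\le1/(2M)$.

\subsection{Formal maps as formal sections}\label{sub:exp}

Let $X$ be a neighborhood of $Y$ and $E=T_X|_Y$.

\begin{lemma}\label{lem:exp}
There is a smooth fiberwise holomorphic map $e(y,\xi)$ from a neighborhood of the zero section of $E$ to $X$ with $e(y,0)=y$, whose fiber derivative $e_\xi$ is the identity at $\xi=0$. For $F=e(y,\xi(y))$ one has
\begin{equation}\label{dF}
\partial F=e_\xi\cdot(\partial\xi+A(\xi)),\qquad \db F=e_\xi\cdot(\db\xi-B(\xi)),
\end{equation}
where $A$ and $B$ are smooth and fiberwise holomorphic, $A(0)$ is the inclusion $T_Y\to E$, and $B(\xi)=O(|\xi|^2)$.
\end{lemma}

Here $\partial F$ and $\db F$ are the derivatives of the holomorphic coordinates of $F$.

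\begin{proof}
For a chart $\phi_i$ of $X$, the map $x\mapsto(d\phi_i)_y^{-1}(\phi_i(x)-\phi_i(y))$ is a holomorphic germ $(X,y)\to(E_y,0)$ tangent to the identity. Average these germs by a partition of unity in $y$, and let $e(y,\cdot)$ be the inverse of the result. The chain rule gives \eqref{dF}. In a chart, $e=y+\xi+O(|\xi|^2)$, so $B=-e_\xi^{-1}\db_ye=O(|\xi|^2)$.
\end{proof}

Consequently, a formal map $F(y,v)$ with values in $X$, with smooth coefficients and $F(y,0)=y$, can be written uniquely as $e(y,\xi)$ for a formal section $\xi=O(v)$ of $E$. Its coefficients are holomorphic if and only if $\db\xi=B(\xi)$.

\subsection{Small divisors}\label{sub:sd}

For trivial $E$ on a K\"ahler manifold, a sharp form of (i) below is due to Hashimoto and Koike \cite{HK}.

\begin{lemma}\label{lem:sd}
Let $E$ be a Hermitian holomorphic bundle on $Y$. There are $C,\ell>0$ with the following properties.
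\begin{enumerate}
\item[(i)] $\varepsilon(E\otimes L_\chi)\ge C^{-1}\dist(\chi,Z(E))^\ell$ for all $\chi\in\T$, where $\dist(\chi,\emptyset)=1$.
\item[(ii)] The set $\{\chi\mid\varepsilon(E\otimes L_\chi)<\delta\}$ has measure at most $C\delta^{1/\ell}$.
\item[(iii)] If $H^1(Y,E\otimes L_\chi)=0$ for one $\chi\in\T^0$, this holds for almost every $\chi\in\T^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness it is enough to prove (i) and (ii) near a point $\chi_0$. Let $\eta_j$ be closed real forms giving a basis of $H^1(Y,\mathbb R)$. The bundles $E\otimes L_\chi$, for $\chi$ near $\chi_0$, are given by the fixed Hermitian bundle $E\otimes L_{\chi_0}$ with the operators $\db_\theta=\db+i\sum\theta_j\eta_j^{0,1}$, where $\theta$ is real and small.

The self-adjoint elliptic operator $\db_\theta^*\db_\theta$ is polynomial in $\theta$, with fixed principal part. So there is $c\in(0,1)$ such that, for small $\theta$, $c$ is not an eigenvalue and the spectral projector of $[0,c)$ is real analytic in $\theta$. The elementary symmetric functions $\sigma_0=1,\sigma_1,\sigma_2,\dots$ of the eigenvalues in $[0,c)$ are therefore real analytic. Let $\sigma_p$ be the last one which is not identically zero. At most $p$ of these eigenvalues are non-zero. If $\sigma_p(\theta)\ne0$, exactly $p$ are non-zero, with product $\sigma_p(\theta)$. Hence
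\[
\varepsilon(E\otimes L_\chi)^2\ge c\,\sigma_p(\theta).
\]
If $\sigma_p(\theta)=0$, then $0$ is an eigenvalue, so $\chi\in Z(E)$. Now (i) is the \L ojasiewicz inequality for $\sigma_p$, and (ii) is the polynomial bound for the measure of the sublevel sets of a non-zero analytic function.

The same argument for the Laplacian on $(0,1)$-forms shows that, near each point, $h^1(E\otimes L_\chi)$ equals its minimum outside a set of measure zero. As $\T^0$ is connected, (iii) follows.
\end{proof}

\subsection{Jump loci of K\"ahler manifolds}\label{sub:jump}

Let $Y$ be K\"ahler. Then $\T^0\cong{\rm Pic}^0(Y)$, and for $\chi\in\T$ we have the Hodge decomposition
\begin{equation}\label{hodge}
H^1(\Gamma,\C_\chi)\cong H^0(Y,\Omega^1_Y\otimes L_\chi)\oplus H^1(Y,L_\chi).
\end{equation}
We use the following known results.
\begin{description}
\item[(J1)] \cite{Wa} Each set $\{\chi\in\T\mid\dim H^1(\Gamma,\C_\chi)\ge k\}$ is a finite union of torsion translates of subtori.
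\item[(J2)] \cite{Be,C,De} There are finitely many fibrations $Y\to\D/\Lambda_i$ over compact hyperbolic orbifolds, inducing surjections $\Gamma\to\Lambda_i$, such that all but finitely many points of $\cG(Y)$ are pull-backs of characters $\kappa$ of some $\Lambda_i$ with $H^1(\Lambda_i,\C_\kappa)\ne0$.
\item[(J3)] \cite[Theorems 5.1 and 5.2]{LPT} If $K_Y$ is pseudo-effective, a non-zero holomorphic map $L_\chi^{-1}\to T_Y$ vanishes nowhere, and its image is a direct summand.
\end{description}
The torsion statement in the next lemma also follows from \cite[Theorem 5.1]{DPPT}.

\begin{lemma}\label{lem:Z}
If $Y$ is K\"ahler and $K_Y$ is pseudo-effective, then $Z(T_Y)$ is a finite set of torsion characters.
\end{lemma}

\begin{proof}
Let $\chi\in Z(T_Y)$. By (J3), $\Omega^1_Y\cong L_\chi\oplus E'$. By \eqref{hodge},
\[
\dim H^1(\Gamma,\C_\psi)=h^0(L_{\chi\psi})+h^0(E'\otimes L_\psi)+h^1(L_\psi).
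\]
The first term is $1$ at $\psi=\chi^{-1}$ and $0$ elsewhere, and the others are upper semicontinuous. So $\chi^{-1}$ is an isolated point of one of the sets in (J1). Only finitely many of these sets are non-empty, since $\Gamma$ is finitely generated. Each has finitely many isolated points, all torsion.
\end{proof}

\section{Proof of Theorem \ref{thm:conv}}\label{sec:conv}

In this section $N=\bigoplus L_{\chi_i}$ is Brjuno.

\subsection{A convergence lemma}

The counting argument below is that of Siegel and Brjuno \cite{Si,Br}; see also \cite{P}.

\begin{lemma}\label{lem:conv}
Let $E$ be a holomorphic bundle such that $Z(E)$ is finite and each of its elements has a positive power in the group generated by $\chi_1,\dots,\chi_d$. Let $R$ be an analytic series on $N\oplus E\oplus(\Omega^1_Y\otimes E)$ with values in $\Lambda^{0,1}\otimes E$. Assume that $R_0=0$ and that $R_1$ depends only on the variable in $N$. Then every formal solution $\xi=O(v)$ of
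\[
\db\xi=R(v,\xi,\partial\xi)
\]
converges.
\end{lemma}

\begin{proof}
Choose $q\ge1$ and $P_\zeta\in\Z^d$ with $\zeta^q=\chi^{P_\zeta}$ for all $\zeta\in Z(E)$, and choose $k_0$ larger than all the $|P_\zeta|$. For $Q\in\N^d$, put $\delta_{Q,\zeta}=\dist(\chi^{-Q},\zeta)$ if $|Q|\ge k_0$, and $\delta_{Q,\zeta}=1$ otherwise. If $|Q|\ge k_0$, then $qQ+P_\zeta\ne0$, so
\begin{equation}\label{delta}
\delta_{Q,\zeta}\ge q^{-1}\dist(\chi^{qQ+P_\zeta},1)\ge q^{-1}\Omega((q+1)|Q|)>0.
\end{equation}

Write $\xi=\sum\xi_Qv^Q$, where $\xi_Q$ is a section of $E\otimes L_{\chi^{-Q}}$. Put $\beta_Q=\|\xi_Q\|_{s+1}$ for $|Q|\ge2$, and $\beta_Q=1+\|\xi_Q\|_{s+1}$ for $|Q|=1$. The coefficient of $v^Q$ in $(v,\xi,\partial\xi)$ has $H^s$-norm at most $C\beta_Q$. For $|Q|\ge k_0$, the bundle $E\otimes L_{\chi^{-Q}}$ has no holomorphic section, by \eqref{delta}. So \eqref{ell}, \eqref{multi} and Lemma \ref{lem:sd}(i) give, for some $M\ge 1$ and all $|Q|\ge\max(2,k_0)$,
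\begin{equation}\label{rec}
\beta_Q\le\prod_{\zeta\in Z(E)}\delta_{Q,\zeta}^{-\ell}\ \sum_{\nu\ge2}M^\nu\sum_{\substack{Q_1+\dots+Q_\nu=Q\\ Q_i\ne0}}\beta_{Q_1}\cdots\beta_{Q_\nu}.
\end{equation}
After enlarging $M$, this also holds for the finitely many $Q$ with $2\le|Q|<k_0$.

Let $|Q|=k$ and iterate \eqref{rec}. We get a sum over planar rooted trees with $k$ leaves, in which each internal vertex has at least two children and each leaf is labelled by a basis vector of $\Z^d$. Such a tree has fewer than $2k$ vertices, so there are at most $(16d)^k$ of them. For an internal vertex $x$, let $Q_x$ be the sum of the labels of the leaves below $x$. The contribution of a tree is at most $C^k\prod_\zeta\prod_x\delta_{Q_x,\zeta}^{-\ell}$. It remains to show, for each $\zeta$, that
\begin{equation}\label{tree}
\sum_x\log(1/\delta_{Q_x,\zeta})\le Ck,
\end{equation}
with $C$ independent of $k$ and of the tree.

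Put $\theta(m)=\Omega((q+1)m)/(2q)$, and call $x$ \emph{$m$-small} if $\delta_{Q_x,\zeta}<\theta(m)$. By \eqref{delta}, an $m$-small vertex has $|Q_x|>m$. If $x'$ is another $m$-small vertex below $x$, then
\[
\dist(\chi^{Q_x-Q_{x'}},1)<2\theta(m)\le\Omega(m),
\]
so $|Q_x|-|Q_{x'}|>m$. The $m$-small vertices form a forest for the order of the tree. Assign each leaf of the tree to its nearest $m$-small ancestor, if there is one. By the two inequalities just proved, a vertex with at most one child in the forest receives more than $m$ leaves. So there are at most $k/m$ such vertices. In a forest, the vertices with two or more children are no more numerous than those with none. Hence there are at most $2k/m$ vertices which are $m$-small. The sum in \eqref{tree} is therefore at most
\[
k\log\frac1{\theta(1)}+\sum_{j\ge0}\frac{2k}{2^j}\log\frac1{\theta(2^{j+1})},
\]
which is $O(k)$ by \eqref{brjuno}. Thus $\beta_Q\le C^{|Q|}$.
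\end{proof}

\subsection{Construction of a parametrization along the foliation}

Let $X$ be formally vertically linearizable. The next lemma is a form of Ueda's theorem; compare \cite{U,K,GS21}.

\begin{lemma}\label{lem:G}
There is a convergent formal map $G(y,v)$ from $N$ to $X$, which is a $C^1$-diffeomorphism near $Y$ equal to the identity on $Y$, such that
\begin{equation}\label{beltrami}
\db G=\partial G\cdot\varphi
\end{equation}
for an analytic series $\varphi(v)=O(v)$ with values in $\Lambda^{0,1}\otimes T_Y$.
\end{lemma}

\begin{proof}
Choose a smooth complex linear splitting $\sigma\colon N\to T_X|_Y$, and put $g(y,w)=e(y,\sigma w)$ for small $w\in N_y$. Derivatives in $y$ are taken at fixed flat coordinates $w$. The map $(\partial g,g_w)\colon T_Y\oplus N\to T_X$ is invertible for small $w$. Hence
\[
\db g=\partial g\cdot a(w)+g_w\cdot b(w)
\]
defines smooth fiberwise holomorphic maps $a$ and $b$, with values in $\Lambda^{0,1}\otimes T_Y$ and $\Lambda^{0,1}\otimes N$. Since $g(y,0)=y$, we have $a(0)=0$. Let $u$ be local holomorphic defining functions of $Y$ inducing the flat coordinates. Then $u\circ g=w+O(|w|^2)$, so $\partial(u\circ g)$ and $\db(u\circ g)$ are $O(|w|^2)$. Hence $b=O(|w|^2)$.

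The series $\hat u_j\circ g=w+O(w^2)$ patch to a formal section of $N$. Let $w=v+\eta(y,v)$ be its fiberwise inverse, and put $G=g(y,v+\eta)$. Then
\begin{equation}\label{Geq}
\db G-\partial G\cdot a(v+\eta)=g_w\cdot\bigl(\db\eta-\partial\eta\cdot a(v+\eta)+b(v+\eta)\bigr).
\end{equation}
The left side is annihilated by $d\hat u_j$, because $\hat u_j\circ G=v$ does not depend on $y$. As $d\hat u_j\cdot g_w$ is invertible, we get
\[
\db\eta=\partial\eta\cdot a(v+\eta)-b(v+\eta).
\]
The right side has order $\ge2$ in $(v,\eta,\partial\eta)$, and $Z(N)=\{\chi_1^{-1},\dots,\chi_d^{-1}\}$. By Lemma \ref{lem:conv}, $\eta$ converges. So $G$ is of class $C^1$, with invertible differential along $Y$, and \eqref{Geq} gives \eqref{beltrami} with $\varphi=a(v+\eta)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}

Let $f\colon\widehat X\to\widehat X'$ be a formal isomorphism. We use it to identify the two copies of $Y$ and their normal bundles. Let $e$, $A$, $B$ now be given by Lemma \ref{lem:exp} for $X'$, and write $F:=f\circ G=e(y,\xi)$, with $\xi$ a formal section of $E=T_{X'}|_Y$. By \eqref{beltrami} and the chain rule, $\db F=\partial F\cdot\varphi$. By \eqref{dF} this reads
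\[
\db\xi=B(\xi)+(\partial\xi+A(\xi))\cdot\varphi(v).
\]
The right side is analytic, and its linear part $A(0)\varphi_1(v)$ depends only on $v$. Since $E$ is an extension of $N$ by $T_Y$, we have $Z(E)\subset Z(T_Y)\cup Z(N)$. By Lemma \ref{lem:conv}, $\xi$ converges.

Thus $F$ and $G$ are $C^1$ maps near the zero section, holomorphic in $v$. In holomorphic coordinates of the targets,
\[
dG=\partial G\cdot(dy+\varphi)+\partial_vG\cdot dv,\qquad dF=\partial F\cdot(dy+\varphi)+\partial_vF\cdot dv.
\]
By the first formula, the $n+d$ components of $dy+\varphi$ and $dv$ span the pull-back by $G$ of the $(1,0)$-forms of $X$. By the second, $F\circ G^{-1}$ is holomorphic. Its formal completion $\tilde f$ satisfies $\tilde f\circ G=f\circ G$ as power series in $v$. Composition with $G$ preserves the leading term of a formal function, so $\tilde f=f$. \qed

\section{Proof of Theorem \ref{thm:div}}\label{sec:div}

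Realizing a divergent equivalence by an infinitely flat change of complex structure is an idea from the theory of Stokes phenomena \cite{MR}. The pseudoconvexity used in Lemma \ref{lem:F} is of the kind found by Ueda \cite{U} near curves of finite type.

\subsection{Functions on an affine bundle}

Let $h$ be a primitive of $\alpha$ on $\D$. Then $\bar h\circ\gamma=\kappa(\gamma)\bar h+c(\gamma)$ for some constants $c(\gamma)$. So $\Lambda$ acts holomorphically on $\D\times\C$ by
\[
\gamma(z,x)=(\gamma z,\ \kappa(\gamma)x+c(\gamma)).
\]
As $\pi$ is open, there is $y_0\in\widetilde Y$ such that $\pi(y_0)$ has trivial stabilizer. Put $p_0=(\pi(y_0),0)$.

\begin{lemma}\label{lem:F}
There is a locally uniformly bounded family $(F_m)_{m\in\Z}$ of holomorphic functions on $\D\times\C$ with $F_m(p_0)=1$ and $F_m\circ\gamma=\chi_1(\gamma)^{2-m}F_m$.
\end{lemma}

\begin{proof}
Let $\Lambda'\subset\Lambda$ be a torsion-free normal subgroup of finite index, and put $W=(\D\times\C)/\Lambda'$. The form $i\alpha\wedge\bar\alpha$ descends to the compact curve $\D/\Lambda'$ and has positive integral. So there is a smooth function $\rho$ on this curve with $i\alpha\wedge\bar\alpha+i\partial\db\rho>0$. The function $\Psi=|x-\overline{h(z)}|^2+\rho(z)$ is an exhaustion of $W$, and
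\[
i\partial\db\Psi=i\,dx\wedge d\bar x+i\alpha\wedge\bar\alpha+i\partial\db\rho>0.
\]
Hence $W$ is Stein. So is $H=\Hom(\Lambda,\C^*)$.

The functions $F(p,\psi)$ on $(\D\times\C)\times H$ with $F(\gamma p,\psi)=\psi(\gamma)F(p,\psi)$ for $\gamma\in\Lambda'$ are the sections of a holomorphic line bundle on $W\times H$, on which $\Lambda/\Lambda'$ acts. The formula $F(\gamma p_0,\psi)=\psi(\gamma)$, $\gamma\in\Lambda$, defines an invariant section over the closed submanifold $(\Lambda p_0/\Lambda')\times H$. Extend it by Cartan's Theorem B, and average over $\Lambda/\Lambda'$. Put $F_m=F(\cdot,\chi_1^{2-m})$. The bound follows because the unitary characters form a compact subset of $H$.
\end{proof}

\subsection{Construction of the first neighborhood}

Write the coordinates of $\C^d$ as $v=(t,v_2,\dots,v_d)$. Let $X_0$ be the quotient of $\widetilde Y\times\C^d$ by
\[
\gamma(y,v)=\bigl(\gamma y,\ \chi_1(\gamma)t,\ \chi_2(\gamma)v_2+c(\gamma)\chi_1(\gamma)^2t^2,\ \chi_3(\gamma)v_3,\dots,\chi_d(\gamma)v_d\bigr).
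\]
On $\{t\ne0\}$, the coordinate $x=v_2/t^2$ is transformed into $\kappa(\gamma)x+c(\gamma)$, which shows that this is an action of $\Gamma$. The normal bundle of $Y=\{v=0\}$ is $\bigoplus L_{\chi_i}$.

Each $L_\psi$ extends uniquely as a flat bundle to any neighborhood of $Y$. The following property of a neighborhood $X$ is invariant under biholomorphisms, whether or not they fix $Y$ pointwise:
\begin{description}
\item[(P)] For every $\psi\in\T$, every holomorphic section of $L_\psi$ on $\widehat X$ converges.
\end{description}

\begin{lemma}\label{lem:P}
$X_0$ has property {\rm(P)}.
\end{lemma}

\begin{proof}
Let $u=\sum u_Q(y)v^Q\ne0$ satisfy $u\circ\gamma=\psi(\gamma)u$. A non-zero coefficient $u_Q$ of lowest degree is a holomorphic section of $L_{\psi\chi^{-Q}}$. So $\chi^Q=\psi$ and $u_Q$ is constant. By independence, $Q$ is determined by $\psi$. Hence these sections form a space of dimension at most one. Give $v_2$ weight $2$ and the other variables weight $1$. The action preserves weights, so each weighted homogeneous component of $u$ is again a section. Therefore $u$ has only one component, and it is a polynomial in $v$.
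\end{proof}

\subsection{Construction of the second neighborhood}

Let $\nu(t)$ be a smooth function supported in a compact annulus centered at $0$. Decompose it as $\nu=\sum_m\nu^{(m)}$ with $\nu^{(m)}(e^{i\theta}t)=e^{im\theta}\nu^{(m)}(t)$, and put
\[
(\mathcal E\nu)(y,v)=\sum_{m\in\Z}F_m\bigl(\pi(y),v_2/t^2\bigr)\,\nu^{(m)}(t).
\]
The $\nu^{(m)}$ decrease rapidly in $m$ together with all their derivatives, and the derivatives of the $F_m$ are locally uniformly bounded. So $\mathcal E\nu$ is smooth on $\widetilde Y\times\C^d$, and for a fixed annulus the operator $\mathcal E$ is continuous for the $C^\infty$ topologies. The function $\mathcal E\nu$ vanishes near $\{t=0\}$, is holomorphic in $(y,x)$ for fixed $t$, and satisfies
\begin{equation}\label{E}
(\mathcal E\nu)\circ\gamma=\chi_1(\gamma)^2\,\mathcal E\nu,\qquad(\mathcal E\nu)(y_0,t,0,\dots,0)=\nu(t).
\end{equation}

Let $\varrho$ be a smooth function on $\C$, equal to $1$ for $|t|\le1/4$ and to $0$ for $|t|\ge1/2$. For integers $2\le M_1<M_2<\cdots$, put
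\[
\tau_j(t)=\varrho(4^jt)\,(4^jt)^{M_j},\qquad\nu_j=\frac{\partial\tau_j/\partial\bar t}{1+\sum_{i\le j}\partial\tau_i/\partial t}.
\]
The function $\nu_j$ is supported in the annulus $\{1/4\le|4^jt|\le1/2\}$, which does not meet the support of $\tau_i$ for $i>j$. Let $(K_j)$ be an exhaustion of $\widetilde Y\times\C^d$ by compact sets. We choose the $M_j$ successively so that
\[
\|\tau_j\|_{C^j}\le4^{-j},\qquad\|t^{-1}\mathcal E\nu_j\|_{C^j(K_j)}\le4^{-j}.
\]
This is possible: $\tau_j\to0$ in $C^\infty$ as $M_j\to\infty$, the denominator of $\nu_j$ has modulus at least $2/3$, and so $\nu_j\to0$ in $C^\infty$ as well.

Put $\tau=t+\sum\tau_j$, $\nu=\sum\nu_j$ and $\mu=\sum\mathcal E\nu_j$. Then $\tau$ is smooth,
\begin{equation}\label{tau}
d\tau=\frac{\partial\tau}{\partial t}\,(dt+\nu\,d\bar t),
\end{equation}
and its Taylor series $\hat\tau=t+\sum4^{jM_j}t^{M_j}$ at $0$ diverges. The function $\mu/t$ is smooth and vanishes to infinite order along $\{t=0\}$.

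On the invariant open set $\{|\mu|<1\}$, consider the smooth almost complex structure whose $(1,0)$-forms are spanned by
\begin{equation}\label{forms}
dy_1,\dots,dy_n,\quad\vartheta_1=dt+\mu\,d\bar t,\quad\vartheta_2=dv_2+2v_2\frac\mu t\,d\bar t,\quad dv_3,\dots,dv_d.
\end{equation}
On $\{t\ne0\}$ we have $t^2dx=\vartheta_2-2(v_2/t)\vartheta_1$, so $\vartheta_2$ may be replaced by $dx$. By \eqref{E}, $\gamma^*\vartheta_1=\chi_1(\gamma)\vartheta_1$, so the structure is $\Gamma$-invariant there. It is also integrable there, since $\mu$ is holomorphic in $(y,x)$:
\[
d\vartheta_1=\Bigl(\sum_i\frac{\partial\mu}{\partial y_i}dy_i+\frac{\partial\mu}{\partial x}dx+\frac{\partial\mu}{\partial t}\vartheta_1\Bigr)\wedge d\bar t.
\]
By continuity, both properties hold on $\{t=0\}$ as well. By the Newlander--Nirenberg theorem, the quotient by $\Gamma$ is a complex manifold $X$, which contains $Y$ as a complex submanifold.

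\subsection{Proof of Theorem \ref{thm:div}}

The structure sheaf of the formal completion along a complex submanifold is the sheaf of infinite jets, along it, of smooth functions $u$ such that $\db u$ vanishes to infinite order. The complex structures of $X$ and $X_0$ agree to infinite order along $Y$. Hence $\widehat X=\widehat X_0$. In particular, the jet of $t$ is a holomorphic section of $L_{\chi_1}$ on $\widehat X$.

Suppose that it converges. Then near $(y_0,0)$ there is a function $u$, holomorphic on $X$, such that $u-t$ vanishes to infinite order along $Y$. On the disc $\Delta=\{y=y_0,\ v_2=\dots=v_d=0\}$, all the forms \eqref{forms} restrict to zero except $\vartheta_1$. By \eqref{E} and \eqref{tau}, $\vartheta_1|_\Delta$ is a multiple of $d\tau$. Hence $u|_\Delta=\phi\circ\tau$ for a holomorphic germ $\phi$. Taking Taylor series gives $t=\phi(\hat\tau(t))$. So $\hat\tau=\phi^{-1}$ converges, a contradiction.

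Thus $X$ does not have property (P). By Lemma \ref{lem:P}, it is not biholomorphic to $X_0$. \qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:generic}}

Let $\D/\Lambda$ be a compact orbifold of genus $g$, and $\kappa\ne1$ a unitary character of $\Lambda$. Then $H^0(\Lambda,\C_\kappa)$ and $H^2(\Lambda,\C_\kappa)$ vanish, and the Euler characteristic gives
\begin{equation}\label{euler}
\dim H^1(\Lambda,\C_\kappa)=2g-2+n(\kappa),
\end{equation}
where $n(\kappa)$ is the number of cone points on whose stabilizer $\kappa$ is non-trivial. This number is locally constant in $\kappa$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (b) implies (a).

Assume (c). By (J1), $\cG(Y)$ consists of torsion characters. If $N$ is Brjuno, then $\chi_i\chi^{-Q}$ has infinite order for $|Q|\ge2$. By \eqref{hodge}, $H^1(Y,N\otimes S^kN^*)=0$ for $k\ge2$, so every neighborhood with normal bundle $N$ is formally vertically linearizable. Lemma \ref{lem:Z} and Theorem \ref{thm:conv} give (b).

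Assume that (c) fails. By (J2) and \eqref{euler}, there are a fibration $Y\to\D/\Lambda$ and a component $S$ of $\Hom(\Lambda,{\rm U}(1))\subset\T$, of positive dimension, such that $H^1(\Lambda,\C_\kappa)\ne0$ for all $\kappa\in S\setminus\{1\}$. Choose a Brjuno pair $(\chi_1,\kappa)\in S\times S$. By the Hodge decomposition on $\D/\Lambda$, there is a non-zero holomorphic $1$-form on $\D$ with character $\kappa$ or $\bar\kappa$. Replacing $\kappa$ by $\kappa^{-1}$ if necessary, we may assume the latter. Put $\chi_2=\kappa\chi_1^2$. Condition \eqref{brjuno} is invariant under ${\rm GL}(2,\Z)$, so $L_{\chi_1}\oplus L_{\chi_2}$ is Brjuno. By Theorem \ref{thm:div}, (a) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Suppose that $\cG(Y)\cap\T^0$ has positive measure. By (J2), $\T^0$ is the identity component of some $\Hom(\Lambda_i,{\rm U}(1))$, and by \eqref{euler} the genus of $\D/\Lambda_i$ is at least $2$. All holomorphic $1$-forms of $Y$ then come from this curve, which is therefore the Albanese image.

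So in case (i), $\cG(Y)\cap\T^0$ has measure zero. For $P\ne0$, the map $(\T^0)^d\to\T^0$, $(\chi_i)\mapsto\chi^P$, preserves the normalized Haar measures. Hence almost every $N$ is Brjuno and satisfies $H^1(Y,N\otimes S^kN^*)=0$ for $k\ge2$. We conclude by Lemma \ref{lem:Z} and Theorem \ref{thm:conv}.

In case (ii), the Albanese image is a smooth curve $\D/\Lambda$ with $\Lambda$ torsion free, and all of ${\rm Pic}^0(Y)$ is pulled back from it. Theorem \ref{thm:div} applies to every multiplicatively independent $d$-tuple.
\end{proof}

\subsection{A projective line bundle over an elliptic curve}

For the surface below, $\cG(Y)=\{1\}$ and the Albanese image is an elliptic curve.

\begin{proposition}\label{prop:ruled}
Let $C$ be an elliptic curve, $D$ a line bundle of degree $2$ on $C$, and $Y=\mathbb P(\cO_C\oplus D)$. For every $\chi\in\T$ of infinite order, some neighborhood of $Y$ with normal bundle $L_\chi$ does not satisfy the formal principle.
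\end{proposition}

\begin{proof}
Let $S$ be the total space of $L_\chi\to C$, with flat fiber coordinate $t$. By Baire's theorem in the closure of $\{\chi^k\}$, there is $\psi\neq 1$ with $\dist(\psi\chi^{-k},1)\le k^{-k}$ for all $k$ in an infinite set $K\subset\Z_{>0}$. For $k\in K$, a multiple of the exponential of an imaginary $\mathbb R$-linear function on $\C$ gives a smooth section $u_k$ of $L_{\psi\chi^{-k}}$ with $|u_k|=k^{k/2}$ and $|\db u_k|=O(k^{-k/2})$. Thus $\hat u=\sum u_kt^k$ diverges, while $\beta=\sum t^k\db u_k$ is a smooth $\db$-closed form on $S$ with values in $L_\psi$.

Let $V_0=L_\psi\oplus\cO$ on $S$, and let $V$ be the same smooth bundle with the operator $\db+\left(\begin{smallmatrix}0&\beta\\0&0\end{smallmatrix}\right)$. Then $U=\left(\begin{smallmatrix}1&\hat u\\0&1\end{smallmatrix}\right)$ is a formal isomorphism $V\to V_0$, equal to the identity on $C$. As $\psi\ne1$, the bundle $V_0|_C$ has a line subbundle of degree $-1$. Let $V'\subset V$ and $V_0'\subset V_0$ be the locally free sheaves of sections whose restriction to $C$ lies in this subbundle. Their restrictions to $C$ are extensions of a line bundle of degree $-1$ by one of degree $1$, so they split. Hence, after a translation of $C$, $X=\mathbb P(V')$ and $X_0=\mathbb P(V_0')$ are formally isomorphic neighborhoods of $Y$ with normal bundle $L_\chi$.

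The fibers over $S$ are the only rational curves in $X$ and $X_0$, so a biholomorphism would preserve the relative tangent bundles. For $\phi\in\T$, the sections of $T_{X/S}\otimes L_\phi$ on $\widehat X$ are the formal trace-free sections of $\End(V')\otimes L_\phi$. For $X_0$, such a section is a Laurent series in $t$ with $k$-th coefficient in $H^0(C,(L_\psi\oplus\cO\oplus L_\psi^{-1})\otimes L_{\phi\chi^{-k}})$. It has at most three terms, so it converges. For $X$ and $\phi=\chi$, the section
\[
t\,U^{-1}\begin{pmatrix}1&0\\0&-1\end{pmatrix}U=t\begin{pmatrix}1&2\hat u\\0&-1\end{pmatrix}
\]
diverges. So $X$ and $X_0$ are not biholomorphic along $Y$.
\end{proof}

\section{Proof of Theorem \ref{thm:lin}}\label{sec:lin}

We double the order of approximation at each step, as Brjuno and R\"ussmann do for vector fields and maps \cite{Br,R}.

\subsection{The inductive step}

Let $f\colon\widehat N\to\widehat X$ be a formal isomorphism. Through $f$ and its differential, we identify the two copies of $Y$, and $E=T_X|_Y$ with $T_Y\oplus N$. Write $f=e(y,\xi)$. Then
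\begin{equation}\label{semilin}
\db\xi=B(\xi),
\end{equation}
and $\xi_1$ is the inclusion $N\to E$. The flat connection identifies the tangent bundle of the total space of $N$ holomorphically with the pull-back of $E$. By \eqref{dF}, $df=e_\xi\cdot J(\xi)$, where
\[
J(\xi)=(\partial\xi+A(\xi),\ \partial_v\xi)={\rm id}+O(v)
\]
is a formal section of $\End E$. Differentiating the second formula of \eqref{dF} with respect to $\xi$ at a solution of \eqref{semilin} gives $\db(e_\xi\eta)=e_\xi(\db\eta-B'(\xi)\eta)$. As $df$ commutes with $\db$, we get
\begin{equation}\label{conj}
(\db-B'(\xi))\bigl(J(\xi)\zeta\bigr)=J(\xi)\,\db\zeta
\end{equation}
for every formal section $\zeta$ of $E$. We write $[\,\cdot\,]_{\le m}$ and $[\,\cdot\,]_{>m}$ for truncations in the degree in $v$.

\begin{lemma}\label{lem:step}
There are $\delta\in(0,1)$ and $C_1\ge1$ with the following property. Let $\xi$ be a solution of \eqref{semilin} with linear part $\xi_1$, let $m\ge1$, and put $p=[\xi]_{\le m}$. Suppose that
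\begin{equation}\label{small}
\|p\|_{s+1,r}+\|\partial_v(p-\xi_1)\|_{s,r}\le\delta.
\end{equation}
Then there is a solution $\xi'$ with $[\xi']_{\le 2m}=p+q$, where $q=O(v^{m+1})$ and $\|q\|_{s+1,r}\le C_1/\omega(2m)$.
\end{lemma}

\begin{proof}
Put $\eta=\xi-p$ and $\beta=B(p)-\db p=[B(p)]_{>m}$. Since $\eta=O(v^{m+1})$, Taylor's formula gives
\begin{equation}\label{eta}
\db\eta-B'(\xi)\eta=\beta+O(v^{2m+2}).
\end{equation}
Let $\zeta=J(p)^{-1}\eta$. As $J(\xi)-J(p)=O(v^m)$, \eqref{conj} and \eqref{eta} give
\begin{equation}\label{cohom}
\db\zeta=J(p)^{-1}\beta+O(v^{2m+1}).
\end{equation}

For $m<k\le2m$, let $\Theta_k$ be the orthogonal projection of $\zeta_k$ on $H^0(Y,E\otimes S^kN^*)$. Then $\Theta=\sum\Theta_k$ is a holomorphic vector field on $N$ vanishing to order $m+1\ge2$ along $Y$. Replacing $f$ by $f\circ\exp(-\Theta)$ changes $\xi$ into a solution $\xi'=\xi-J(\xi)\Theta+O(v^{2m+1})$. This leaves $p$ unchanged and replaces $\zeta_k$ by $\zeta_k-\Theta_k$ for $m<k\le2m$. So we may assume that these $\zeta_k$ are orthogonal to the holomorphic sections. By \eqref{ell},
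\[
\|\zeta_k\|_s\le C\,\omega(2m)^{-1}\|\db\zeta_k\|_s\qquad(m<k\le2m).
\]

By \eqref{sob}, \eqref{multi} and \eqref{small}, $\|J(p)-{\rm id}\|_{s,r}\le C\delta$. If $\delta$ is small, the $\|\cdot\|_{s,r}$-norms of $J(p)^{\pm1}$, $B(p)$ and $B'(p)$ are therefore bounded independently of $m$, $r$ and $p$. Since $q=[J(p)\zeta]_{\le2m}$, \eqref{cohom} gives $\|q\|_{s,r}\le C/\omega(2m)$. Finally, $\db q=[\beta+B'(p)q]_{\le2m}$ by \eqref{eta}, so \eqref{ell} gives a bound of the same form for $\|q\|_{s+1,r}$.
\end{proof}

\subsection{Convergence}

Assume \eqref{spectral}. Start from $p_0=\xi_1$ and $r_0\in(0,1]$ with $\|p_0\|_{s+1,r_0}\le\delta/3$. Suppose that $p_j$ is the truncation of a solution at degree $m=2^j$, and that \eqref{small} holds for $(p_j,r_j)$. Let $q_j$ be given by Lemma \ref{lem:step}, and put
\[
p_{j+1}=p_j+q_j,\qquad r_{j+1}=r_j\lambda_j^{1/m},\qquad\lambda_j=\frac{\delta\,r_j\,\omega(2m)}{8C_1m^2}<1.
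\]
The terms of $q_j$ have degrees in $(m,2m]$. Hence
\[
\|q_j\|_{s+1,r_{j+1}}\le\frac{\lambda_jC_1}{\omega(2m)}\le\frac\delta{8m^2},\qquad
\|\partial_vq_j\|_{s,r_{j+1}}\le\frac{2m\lambda_jC_1}{r_j\,\omega(2m)}=\frac\delta{4m}.
\]
The sum of these bounds over all $j$ is $2\delta/3$. So \eqref{small} holds for $(p_{j+1},r_{j+1})$, and the induction continues. Moreover
\[
\log\frac1{r_{j+1}}=(1+2^{-j})\log\frac1{r_j}+2^{-j}\log\frac{8C_14^j}{\delta\,\omega(2^{j+1})}.
\]
The product $\prod(1+2^{-j})$ converges, and the last terms are summable by \eqref{spectral}. Thus $r_\infty=\lim r_j>0$.

The series $\xi^\infty=\lim p_j$ solves \eqref{semilin}, and $\|\xi^\infty\|_{s+1,r_\infty}\le\delta$. The map $e(y,\xi^\infty)$ is therefore holomorphic near the zero section. It is the identity on $Y$ and has invertible differential there, so it is a full linearization.

\subsection{Verification of \eqref{spectral}}

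If $N=\bigoplus L_{\chi_i}$, then $\varepsilon_k$ is the minimum of the numbers $\varepsilon(T_Y\otimes L_{\chi^{-Q}})$ and $\varepsilon(L_{\chi_i\chi^{-Q}})$ for $|Q|=k$. For $k\ge2$, these characters have the form $\chi^P$ with $0<|P|\le k+1$. In (i) and (ii), $E$ stands for $T_Y$ or $\cO_Y$.

\smallskip
(i) For $P\ne0$, the map $(\chi_i)\mapsto\chi^P$ is a homomorphism of $\T^d$ onto an open subgroup of $\T$. By Lemma \ref{lem:sd}(ii), the set where $\varepsilon(E\otimes L_{\chi^P})<|P|^{-\ell(d+1)}$ has measure at most $C|P|^{-d-1}$. By the Borel--Cantelli lemma, for almost every $(\chi_i)$ the sequence $1/\varepsilon_k$ has polynomial growth.

\smallskip
(ii) Let $q$ be a common order of the elements of $Z(T_Y)$. Only finitely many $\psi\in\T$ satisfy $\psi^q=1$, and $\varepsilon(E\otimes L_\psi)$ is bounded below for them. If $\chi^{qP}\ne1$, then $\dist(\chi^P,Z(E))\ge\Omega(q|P|)/q$. By Lemma \ref{lem:sd}(i), $\omega(m)\ge c\,\Omega(q(m+1))^\ell$ for some $c>0$, where an empty minimum in the definition of $\Omega$ is read as $1$.

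\smallskip
(iii) A change of metric on $Y$ changes the $\varepsilon_k$ by bounded factors. We use the K\"ahler--Einstein metric, which has negative Ricci curvature. The Bochner--Kodaira formula gives $\varepsilon(T_Y\otimes F)\ge c>0$ for all unitary flat $F$. For sections $u$ of $F=N\otimes S^kN^*$, it gives $2\|\db u\|_{L^2}^2=\|\nabla u\|_{L^2}^2$, where $\nabla$ is the flat connection.

The monodromy image of $[\Gamma,\Gamma]$ is dense in ${\rm SU}(d)$. The pairs generating a dense subgroup of ${\rm SU}(d)$ form a non-empty open set, so there is such a pair which is the image of some $\gamma_1,\gamma_2\in\Gamma$. By \cite[Appendix A]{Do}, there are $c,a>0$ such that $\max_i|\gamma_iw-w|\ge c|\lambda|^{-a}|w|$ for every vector $w$ in an irreducible representation of highest weight $\lambda\ne0$. For $k\ge2$, the fiber $\C^d\otimes S^k(\C^d)^*$ of $F$ has no invariant vector, because $S^k(\C^d)$ is irreducible of dimension $>d$. Its highest weights are $O(k)$. So every vector $w$ of this fiber satisfies
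\[
|w|\le Ck^a\max_i|\gamma_iw-w|.
\]

View $u$ as an equivariant function on $\widetilde Y$. Fix a connected relatively compact domain $U\subset\widetilde Y$ with smooth boundary which contains a fundamental domain and its translates by $\gamma_1$ and $\gamma_2$. Let $w$ be the mean of $u$ on $U$. The Poincar\'e inequality gives $\|u-w\|_{L^2(U)}\le C\|\nabla u\|_{L^2}$. By equivariance, $|\gamma_iw-w|\le C\|\nabla u\|_{L^2}$. Hence $\|u\|_{L^2}\le Ck^a\|\nabla u\|_{L^2}$, and $1/\varepsilon_k$ has polynomial growth. This completes the proof of Theorem \ref{thm:lin}. \qed

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
By Lemma \ref{lem:sd}(iii), for almost every $(\chi_i)\in(\T^0)^d$ the groups $H^1(Y,L_{\chi^P})$ and $H^1(Y,T_Y\otimes L_{\chi^P})$ vanish for all $P\ne0$. Every neighborhood with normal bundle $\bigoplus L_{\chi_i}$ is then formally full-linearizable, and Theorem \ref{thm:lin}(i) applies.
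\end{proof}

\begin{thebibliography}{BDPP}

\bibitem[A]{A} V. I. Arnol'd, Bifurcations of invariant manifolds of differential equations, and normal forms of neighborhoods of elliptic curves, Funkcional. Anal. i Prilo\v zen. {\bf 10} (1976), no. 4, 1--12.

\bibitem[Be]{Be} A. Beauville, Annulation du $H^1$ pour les fibr\'es en droites plats, Lecture Notes in Math. {\bf 1507}, Springer (1992), 1--15.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. {\bf 22} (2013), 201--248.

\bibitem[Br]{Br} A. D. Brjuno, Analytical form of differential equations, Trans. Moscow Math. Soc. {\bf 25} (1971), 131--288; {\bf 26} (1972), 199--239.

\bibitem[C]{C} F. Campana, Ensembles de Green--Lazarsfeld et quotients r\'esolubles des groupes de K\"ahler, J. Algebraic Geom. {\bf 10} (2001), 599--622.

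\bibitem[De]{De} T. Delzant, Trees, valuations and the Green--Lazarsfeld set, Geom. Funct. Anal. {\bf 18} (2008), 1236--1250.

\bibitem[Do]{Do} D. Dolgopyat, On mixing properties of compact group extensions of hyperbolic systems, Israel J. Math. {\bf 130} (2002), 157--205.

\bibitem[DPPT]{DPPT} S. Druel, J. V. Pereira, B. Pym, F. Touzet, Numerically flat foliations and holomorphic Poisson geometry, arXiv:2411.08806.

\bibitem[FT]{FT} S. Filip, V. Tosatti, Nonlinearizable embeddings of elliptic curves in rational surfaces, arXiv:2605.04160.

\bibitem[GS21]{GS21} X. Gong, L. Stolovitch, Equivalence of neighborhoods of embedded compact complex manifolds and higher codimension foliations, Arnold Math. J. {\bf 8} (2022), 61--145.

\bibitem[GS]{GS} X. Gong, L. Stolovitch, On neighborhoods of embedded complex tori, Math. Ann. (2024), doi:10.1007/s00208-024-02975-w.

\bibitem[Gr]{Gr} H. Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, Math. Ann. {\bf 146} (1962), 331--368.

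\bibitem[GL]{GL} M. Green, R. Lazarsfeld, Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville, Invent. Math. {\bf 90} (1987), 389--407.

\bibitem[G]{G} P. Griffiths, The extension problem in complex analysis II; embeddings with positive normal bundle, Amer. J. Math. {\bf 88} (1966), 366--446.

\bibitem[HK]{HK} Y. Hashimoto, T. Koike, Ueda's lemma via uniform H\"ormander estimates for flat line bundles, preprint (2022).

\bibitem[HR]{HR} H. Hironaka, H. Rossi, On the equivalence of imbeddings of exceptional complex spaces, Math. Ann. {\bf 156} (1964), 313--333.

\bibitem[Hi]{Hi} A. Hirschowitz, On the convergence of formal equivalence between embeddings, Ann. of Math. {\bf 113} (1981), 501--514.

\bibitem[IP]{IP} Y. S. Ilyashenko, A. S. Pjartli, Neighborhoods of zero type imbeddings of complex tori, Trudy Sem. Petrovsk. {\bf 5} (1979), 85--95.

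\bibitem[K]{K} T. Koike, Higher codimensional Ueda theory for a compact submanifold with unitary flat normal bundle, Nagoya Math. J. {\bf 238} (2020), 104--136.

\bibitem[KS]{KS} T. Koike, L. Stolovitch, On neighborhoods of projective space bundles over elliptic curves, arXiv:2501.11497.

\bibitem[LPT]{LPT} F. Loray, J. V. Pereira, F. Touzet, Singular foliations with trivial canonical class, Invent. Math. {\bf 213} (2018), 1327--1380.

\bibitem[LTV]{LTV} F. Loray, F. Touzet, S. Voronin, Two dimensional neighborhoods of elliptic curves: analytic classification in the torsion case, arXiv:2001.03033.

\bibitem[MR]{MR} J. Martinet, J.-P. Ramis, Probl\`emes de modules pour des \'equations diff\'erentielles non lin\'eaires du premier ordre, Publ. Math. IH\'ES {\bf 55} (1982), 63--164.

\bibitem[O]{O} S. Ogawa, On holomorphic tubular neighborhoods of compact Riemann surfaces, arXiv:2402.07050.

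\bibitem[Ou]{Ou} W. Ou, A characterization of uniruled compact K\"ahler manifolds, preprint (2025).

\bibitem[P]{P} J. P\"oschel, On invariant manifolds of complex analytic mappings near fixed points, Exposition. Math. {\bf 4} (1986), 97--109.

\bibitem[R]{R} H. R\"ussmann, Stability of elliptic fixed points of analytic area-preserving mappings under the Bruno condition, Ergodic Theory Dynam. Systems {\bf 22} (2002), 1551--1573.

\bibitem[Si]{Si} C. L. Siegel, Iteration of analytic functions, Ann. of Math. {\bf 43} (1942), 607--612.

\bibitem[SW]{SW} L. Stolovitch, X. Wu, On neighborhoods of embedded toroidal and Hopf manifolds and their foliations, arXiv:2510.26454.

\bibitem[U]{U} T. Ueda, On the neighborhood of a compact complex curve with topologically trivial normal bundle, J. Math. Kyoto Univ. {\bf 22} (1982/83), 583--607.

\bibitem[Wa]{Wa} B. Wang, Torsion points on the cohomology jump loci of compact K\"ahler manifolds, Math. Res. Lett. {\bf 23} (2016), 545--563.

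\bibitem[Wu]{Wu} X. Wu, Linearisation problem under finite \'etale cover, arXiv:2606.03039.

\end{thebibliography}
\end{document}
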